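\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{palatino}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cptwobar}{\overline{\C P}{}^2}
\newcommand{\Lk}{L^{\otimes k}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title{On Liouville domains and symplectic caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Liouville domain in a closed integral symplectic manifold is disjoint from a symplectic hypersurface dual to a multiple of the symplectic class, which may be taken through any point of the complement. Mark and Tosun proved this for Weinstein domains, after shrinking the domain; neither restriction is needed. The proof extends Donaldson's theorem to all compact symplectic manifolds with concave boundary, and shows that the complement of the hypersurface in such a manifold is a Weinstein cobordism. In dimension four it follows that the reduced contact invariant vanishes for every contact type hypersurface in $S^2\times S^2$ or in $\C P^2\# m\cptwobar$ with $m\leq 9$, and that no naturally oriented Brieskorn sphere occurs as such a hypersurface when $m\leq 7$. Both bounds are sharp. We also prove Beiner's conjecture that Liouville domains in positive symplectic 4-manifolds have finite ECH capacities.
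\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and results in dimension four}\label{intro1}

Let $(X,\omega)$ be a closed, connected symplectic manifold. A local primitive $\lambda$ of $\omega$ has a {\it Liouville field} $V$, defined by $\iota_V\omega=\lambda$. A closed submanifold $Y\subset X$ of codimension one has {\it contact type} if it is transverse to a Liouville field defined near it, and then $\xi=\ker\lambda|_Y$ is a contact structure. When $Y$ is connected and separates $X$, the field points out of the {\it convex side} $W$ and into the {\it concave side} $Z$.

A compact submanifold $W\subset X$ of codimension zero is a {\it Liouville domain} if $\omega$ has a primitive on all of $W$ whose Liouville field points out along $\partial W$. It is a {\it Weinstein domain} if, in addition, the field is gradient-like for a Morse function having $\partial W$ as its top level set. Thus one can ask three successively stronger things of a hypersurface: that it have contact type, that it bound a Liouville domain, or that it bound a Weinstein domain.

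Mark and Tosun \cite{MT} studied the strongest condition. Their main theorem gives symplectic hypersurfaces in the complement of a Weinstein domain, once the domain has been shrunk by its Liouville flow. From this they derived restrictions on the 3-manifolds that bound Weinstein domains in rational surfaces. They left open the following.

\begin{question}[{\cite[Section 1.2]{MT}}]\label{mainq}
Is it necessary to shrink the domain? Does the theorem hold for Liouville domains?
\end{question}

Our main result, Theorem \ref{mainthm} below, shows in all dimensions that the theorem holds for Liouville domains and without shrinking. We first describe the consequences in dimension four.

Following \cite{MT}, call a closed symplectic 4-manifold {\it positive} if $c_1(X)\cdot[\omega]>0$. Such a manifold is a blowup of $\C P^2$ or of a ruled surface \cite{Liu,OO}. Every symplectic form on $S^2\times S^2$, or on $\C P^2\# m\cptwobar$ with $m\leq 9$, is positive \cite[Proposition 2.3]{MT} and has $c_1^2\geq 0$. We write $c_{red}(\xi)$ for the image of the contact invariant $c^+(\xi)\in HF^+(-Y)$ in reduced Heegaard Floer homology, with coefficients in $\Z/2\Z$.

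\begin{theorem}\label{obstrthm}
Let $(Y,\xi)$ be a connected contact type hypersurface in a positive symplectic 4-manifold $X$. (Such a hypersurface always separates.) Assume that
\begin{itemize}
\item[a)] the convex side of $Y$ is a Liouville domain, or
\item[b)] $c_1(X)^2\geq 0$.
\end{itemize}
Then the interior of the concave side contains a closed, connected symplectic surface $\Sigma$ with $\Sigma\cdot\Sigma>\max\{0,2g(\Sigma)-2\}$, and $c_{red}(\xi)=0$.
\end{theorem}

For Weinstein domains this is \cite[Theorem 1.7]{MT}. Case (b) makes no assumption on the convex side, not even exactness. Its range is sharp: $\Sigma(2,3,7)$ is a contact type hypersurface for a positive form on $\C P^2\#10\cptwobar$, and all its strongly fillable contact structures have $c_{red}\neq0$ \cite[Section 3.3 and Corollary 2.6]{MT}.

By a Brieskorn sphere we always mean an integer homology sphere $\Sigma(p_1,\ldots,p_\ell)$ other than $S^3$, oriented as the link of a singularity. As in \cite{MT}, in a contact type embedding this is required to be its orientation as the boundary of the convex side. If a Brieskorn sphere $Y$ bounds a Weinstein domain in a positive rational surface, then by \cite[Theorem 1.4]{MT} the domain has an even, negative definite intersection form of rank $4d(Y)$, where $d$ is the Heegaard Floer correction term. It turns out that only one such form occurs.

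\begin{theorem}\label{E8thm}
Let $W$ be a Liouville domain in a positive symplectic 4-manifold $X$, whose boundary $Y$ is an integer homology sphere. Then one of the following holds:
\begin{enumerate}
\item $W$ is an integer homology ball.
\item $X$ is rational, $W$ has intersection form $-E_8$, $c_1(X)|_W=0$, and $d(Y)=2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{brieskorncor}
If the hypersurface $Y$ in Theorem \ref{obstrthm} is a Brieskorn sphere, then $d(Y)=2$ and $X$ is diffeomorphic to $\C P^2\# m\cptwobar$ with $m\geq8$. In particular, no Brieskorn sphere is a contact type hypersurface for any symplectic form on $S^2\times S^2$ or on $\C P^2\# m\cptwobar$, $m\leq7$.
\end{corollary}

The last statement is \cite[Corollary 1.5]{MT} with the Weinstein hypothesis removed. It extends the theorem of \cite{MTctype} on hypersurfaces in $\R^4$; related obstructions to rational homology ball fillings appear in \cite{ACM}. The bound is sharp because $\Sigma(2,3,5)$ bounds a Weinstein domain in $\C P^2\#8\cptwobar$ \cite[Section 1.1]{MT}. Proposition \ref{torusprop} shows that this is the only example among the spheres $\Sigma(p,q,jpq\pm1)$. We have not been able to decide whether it is the only Brieskorn sphere that occurs.

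Theorem \ref{obstrthm} also settles a conjecture of Beiner \cite[Conjecture 1.2]{Beiner}, who noted that the Weinstein case follows from \cite{MT} and \cite{Chen}.

\begin{corollary}\label{ECHcor}
All ECH capacities of a Liouville domain in a positive symplectic 4-manifold are finite.
\end{corollary}

\subsection{Rational convexity and the main structural theorems}\label{intro2}

In this subsection the dimension is $2n\geq4$. A {\it symplectic hypersurface} is a closed symplectic submanifold of codimension two, possibly disconnected.

A compact subset of a projective manifold is rationally convex if its complement is a union of algebraic hypersurfaces. Work of Duval and Sibony \cite{DS} ties this property to K\"ahler forms, and Donaldson's hypersurfaces \cite{Don} give it a meaning in any closed integral symplectic manifold. In that setting, Auroux, Gayet and Mohsen \cite{AGM} proved it for isotropic submanifolds. Mark and Tosun \cite[Theorem 1.12]{MT} adapted their argument to the skeleton of a Weinstein domain. The resulting hypersurface avoids a neighborhood of the skeleton that depends on the degree, which is why the domain must be shrunk.

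Our construction takes place entirely outside the domain. A {\it cap} $(Z,\omega,\lambda)$ is a compact symplectic manifold with a primitive $\lambda$ near $\partial Z$ whose Liouville field points inward. It carries a class $[\omega,\lambda]\in H^2(Z,\partial Z;\R)$, represented by $\omega-d(\rho\lambda)$ for a cutoff function $\rho$ equal to 1 near $\partial Z$.

Given a symplectic hypersurface $\Sigma\subset\Int Z$, we call a primitive of $\omega$ on $Z-\Sigma$ {\it Weinstein} if its Liouville field is gradient-like for a Morse function $\varphi:Z-\Sigma\to\R$ such that
\begin{itemize}
\item $\partial Z$ is a regular level set, on which $\varphi$ is minimal;
\item near $\Sigma$ we have $\varphi=-\log|F|$, where $F$ is a section of a hermitian line bundle that vanishes transversely along $\Sigma$.
\end{itemize}
In this situation $Z$ is the union of a disk bundle over $\Sigma$ and a Weinstein cobordism from $\partial Z$ to the corresponding circle bundle.

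\begin{theorem}\label{mainthm}
Let $(X,\omega)$ be a closed symplectic manifold, $c\in H^2(X;\Z)$ a lift of $\frac1{2\pi}[\omega]$, and $(W,\lambda)$ a Liouville domain in $X$. For all sufficiently large $k$ the following are equivalent:
\begin{enumerate}
\item $kc|_W=0$ in $H^2(W;\Z)$.
\item Every point of $X-W$ lies on a symplectic hypersurface $\Sigma\subset X-W$ that is Poincar\'e dual to $kc$.
\end{enumerate}
Moreover, $\Sigma$ can be chosen so that $\omega$ has a primitive on $X-\Sigma$ which is Weinstein on $(X-\Int W)-\Sigma$, and which on $W$ differs from $\lambda$ by a closed form of size $O(1/k)$. If $W$ is Weinstein, then $W$ is a sublevel set of a Weinstein structure on $(X-\Sigma,\omega)$.
\end{theorem}

Since $c|_W$ is torsion, (1) says that $k$ is a multiple of its order. Some condition of this kind is unavoidable, as a neighborhood of $\R P^2\subset\C P^2$ shows, and one is also imposed in the proof in \cite{MT}.

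The complement of a symplectic hypersurface dual to a positive multiple of $[\omega]$ is the interior of a Liouville domain \cite{Giroux}, so it is exhausted by Liouville domains in $X$. Theorem \ref{mainthm} therefore gives a complete description of the sets that such hypersurfaces can avoid.

\begin{corollary}\label{hullcor}
Let $(X,\omega)$ be closed with $\frac1{2\pi}[\omega]$ integral, let $K\subset X$ be compact, and let $p\in X-K$. There is a symplectic hypersurface through $p$, disjoint from $K$ and dual to a positive multiple of $[\omega]$, if and only if $K$ lies in a Liouville domain that does not contain $p$.\hfill$\Box$
\end{corollary}

The same construction applies to caps, whether or not their boundaries are fillable.

\begin{theorem}\label{capthm}
Let $(Z,\omega,\lambda)$ be a cap of dimension $2n$.
\begin{itemize}
\item[a)] Suppose $c\in H^2(Z,\partial Z;\Z)$ is a lift of $\frac1{2\pi}[\omega,\lambda]$. For all sufficiently large $k$ there is a symplectic hypersurface $\Sigma\subset\Int Z$, Lefschetz dual to $kc$, such that $\omega$ has a Weinstein primitive on $Z-\Sigma$ equal to $\lambda$ near $\partial Z$.
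\item[b)] With no integrality assumption, there are symplectic hypersurfaces $\Sigma\subset\Int Z$ whose Lefschetz duals, after positive rescaling, are arbitrarily close to $[\omega,\lambda]$.
\end{itemize}
In both cases the pair $(Z,\Sigma)$ is $(n-1)$-connected, and $\Sigma$ can be taken through any given interior point.
\end{theorem}

When $\partial Z$ is empty these are theorems of Donaldson \cite{Don} and Giroux \cite{Giroux}. Presas \cite{Presas} treated convex boundary, where the hypersurface meets the boundary. Auroux, Donaldson and Katzarkov \cite{ADK} adapted Donaldson's method to the complement of the zero set of a near-symplectic form. In dimension four, Li and Mak \cite{LM} call a cap containing a symplectic surface dual to a multiple of $[\omega,\lambda]$ a {\it Donaldson cap}. By Theorem \ref{capthm}, every cap with rational relative class is of this kind.

\begin{remark}
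In \cite[Section 1.2]{MT} there is a Liouville domain with disconnected complement that meets every Donaldson divisor of large degree, because those divisors are connected. This is consistent with Theorem \ref{mainthm}. Our hypersurface has one component in each component of $X-W$, and the sections that define it are exponentially large at $\partial W$, so they do not satisfy Donaldson's uniform bounds.
\end{remark}

\subsection{Organization}

Section \ref{foursec} deduces Theorems \ref{obstrthm} and \ref{E8thm} and Corollary \ref{brieskorncor} from Theorem \ref{capthm}. Section \ref{appsec} contains the proof of Corollary \ref{ECHcor}, further applications, and an example. Theorems \ref{mainthm} and \ref{capthm} are proved in Section \ref{proofsec}, which is independent of Sections \ref{foursec} and \ref{appsec}.

\section{Proof of Theorems \ref{obstrthm} and \ref{E8thm}}\label{foursec}

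\subsection{Obstruction to contact type embeddings}

Let $X$ be a positive symplectic 4-manifold. By \cite{Liu,OO} (see also \cite{MS}) we have $b^+(X)=1$, and $X$ is either rational or a symplectic blowup of a ruled surface over a base of positive genus. In the second case let $f\in H^2(X;\Z)$ be dual to the fiber. Then $H^1(X)$ is pulled back from the base, and the cup product of two of its elements is their intersection number on the base times $f$. Since $f\neq0$ and $f^2=0$, no class of positive square is orthogonal to $f$. So in both cases:
\begin{equation}\label{lefschetz}
\text{if $x^2>0$, the form $(a,b)\mapsto\langle a\cup b\cup x,[X]\rangle$ on $H^1(X;\R)$ is nondegenerate.}
\end{equation}

If $Y\subset X$ has contact type, then $\omega|_Y$ is exact, so $\int_Ya\wedge\omega=0$ for every closed 1-form $a$ on $X$. By \eqref{lefschetz} the class dual to $Y$ vanishes. Hence a connected contact type hypersurface separates, a fact that goes back to \cite{ABW}.

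Let $W$ and $Z$ be its convex and concave sides, and let $w\in H^2(X;\R)$ be the extension by zero of the class $[\omega,\lambda]$ of $Z$. With $Y$ oriented as $\partial W$, Stokes' theorem gives
\begin{equation}\label{wpositive}
w^2=w\cdot[\omega]=\int_Z\omega^2+\int_Y\lambda\wedge d\lambda>0.
\end{equation}

We use the following result of Mark and Tosun, whose proof is Floer-theoretic.

\begin{theorem}[{\cite[Theorem 1.7(a)]{MT}}]\label{MTa}
Let $(Y,\xi)$ be a connected, separating contact type hypersurface in a closed symplectic 4-manifold. If the interior of the concave side contains a closed, connected symplectic surface $\Sigma$ with $\Sigma\cdot\Sigma>\max\{0,2g(\Sigma)-2\}$, then $c_{red}(\xi)=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{obstrthm}]
We claim that $c_1(X)\cdot w>0$. In case (a) we may take $\lambda$ to be defined on all of $W$, since this does not change the isotopy class of $\xi$. Then $w=[\omega]$, and the claim is the positivity of $X$. In case (b) we have $c_1(X)^2\geq0$ and $w^2>0$, and both classes pair positively with $[\omega]$. As $b^+(X)=1$, the claim follows from the light cone lemma.

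The cap $Z$ is connected. Theorem \ref{capthm}(b) therefore gives a connected symplectic surface $\Sigma\subset\Int Z$ with $\Sigma\cdot\Sigma>0$ and $\langle c_1(X),\Sigma\rangle>0$. By adjunction,
\[
\Sigma\cdot\Sigma=2g(\Sigma)-2+\langle c_1(X),\Sigma\rangle>2g(\Sigma)-2,
\]
and Theorem \ref{MTa} applies.
\end{proof}

\subsection{Constraints on homology spheres}

The first lemma is the grading argument from the proof of \cite[Theorem 1.4]{MT}.

\begin{lemma}\label{dlemma}
Let $(Y,\xi)$ be a contact integer homology sphere with $c_{red}(\xi)=0$, and let $W$ be a negative definite strong filling with $b_1(W)=0$. Then $4d(Y)=c_1(W)^2+b_2(W)$.
\end{lemma}

\begin{proof}
The class $c^+(\xi)$ is nonzero because $\xi$ is strongly fillable \cite{Ghiggini}. It lies in $\ker U$, and by hypothesis it lies in the image of $HF^\infty(-Y)$. So its degree is $d(-Y)=-d(Y)$. Its degree is also
\[
-\tfrac14\big(c_1(W)^2-3\sigma(W)-2\chi(W)\big)-\tfrac12,
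\]
and here $\sigma(W)=-b_2(W)$ and $\chi(W)=1+b_2(W)$.
\end{proof}

Let $I_{1,m}$ be the lattice with orthogonal basis $H,E_1,\ldots,E_m$, where $H^2=1$ and $E_i^2=-1$, and put $\kappa_m=3H-\sum E_i$. For $m\geq3$, a real class $x=x_0H-\sum x_iE_i$ is {\it reduced} if
\[
x_1\geq\cdots\geq x_m\geq0\qquad\text{and}\qquad x_0\geq x_1+x_2+x_3.
\]
For any symplectic form on $\C P^2\# m\cptwobar$ with $m\geq3$, the second cohomology can be identified with $I_{1,m}$ so that $c_1=\kappa_m$ and $[\omega]$ is reduced \cite{LL01,KK}.

\begin{lemma}\label{latticelemma}
Let $x$ be reduced with $\kappa_m\cdot x>0$. A negative definite unimodular sublattice $\Lambda\subset I_{1,m}$ orthogonal to both $x$ and $\kappa_m$ is zero or isomorphic to $-E_8$.
\end{lemma}

\begin{proof}
First, the hypotheses on $x$ imply $x^2\geq0$. Indeed, write $x_0=x_1+x_2+x_3+t$ with $t\geq0$. Since $\sum_{i\geq1}x_i<3x_0$, we have
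\begin{align*}
x^2&\geq x_0^2-x_1^2-x_2^2-x_3(3x_0-x_1-x_2)\\
&=2(x_1x_2-x_3^2)+t(t+2x_1+2x_2-x_3)\geq0.
\end{align*}

The lattice $\Lambda$ is even because $\kappa_m$ is characteristic, so it suffices to show that its rank is at most 8. This is clear for $m\leq8$, and we proceed by induction.

For $m\geq9$ set $y=x-x_m\kappa_m$. This class is reduced, is orthogonal to $E_m$ and to $\Lambda$, and satisfies $\kappa_m\cdot y=\kappa_m\cdot x+(m-9)x_m>0$. Hence $y\neq0$ and $y^2\geq0$, so every class orthogonal to $y$ has nonpositive square.

Let $P$ be the orthogonal projection of $E_m$ to $\Lambda\otimes\R$. It lies in $\Lambda$ by unimodularity. The class $E_m-P$ is orthogonal to $y$, so
\[
0\geq(E_m-P)^2=-1-P^2.
\]
Since $\Lambda$ is even and negative definite, this forces $P=0$. Thus $\Lambda\subset I_{1,m-1}$, where it is orthogonal to $y$ and to $\kappa_{m-1}$. As $\kappa_{m-1}\cdot y=\kappa_m\cdot y>0$, the inductive hypothesis applies.
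\end{proof}

Now let $Y$ be any integer homology sphere of contact type in a positive $X$. For $j=1,2$ we have $H^j(X)=H^j(W,Y)\oplus H^j(Z,Y)$, and cup products between the two summands vanish. The class $w$ lies in the second summand and has positive square. It follows that $\Lambda=H^2(W,Y;\Z)$ is negative definite and unimodular. It also follows, by \eqref{lefschetz}, that $b_1(W)=0$. Since $H_1(W;\Z)$ is a summand of the free group $H_1(X;\Z)$, it vanishes.

\begin{proof}[Proof of Theorem \ref{E8thm}]
Here $\Lambda$ is orthogonal to $[\omega]$. If $\Lambda=0$ then $W$ is a homology ball, so assume $\Lambda\neq0$.

Suppose $X$ is not rational, and let $E_1,\ldots,E_m$ be the exceptional classes of the blowups. The class $f$ is a product of classes in $H^1(X)=H^1(Z,Y)$, so it is orthogonal to $\Lambda$. Hence $\Lambda$ embeds isometrically in $f^\perp/\Z f$, the diagonal lattice with basis $E_1,\ldots,E_m$. Its image is an orthogonal summand, and so contains some $E_i$. Thus $E_i+jf\in\Lambda$ for some integer $j$, and this class has zero area. But $E_i$ and $f-E_i$ are both represented by symplectic spheres, so $0<[\omega]\cdot E_i<[\omega]\cdot f$. This is a contradiction, and $X$ is rational.

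On a rational surface, the wall crossing formula \cite{LL95} and Taubes' constraints \cite{Taubes95} give the following alternative (see \cite{MS}). If $A\in H^2(X;\Z)$ satisfies $A^2+c_1(X)\cdot A\geq0$, then at least one of the classes $A$ and $-c_1(X)-A$ is zero or has positive area.

Let $A$ be the component of $-c_1(X)$ in $\Lambda$. Then $A^2+c_1(X)\cdot A=0$. The class $A$ has zero area and $-c_1(X)-A$ has negative area, so $A=0$. This says that $c_1(X)|_W=0$, and in particular $\Lambda$ is even. Its rank is then at least 8, so $X\cong\C P^2\# m\cptwobar$ with $m\geq8$. Lemma \ref{latticelemma} gives $\Lambda\cong-E_8$. Finally, $d(Y)=2$ by Theorem \ref{obstrthm} and Lemma \ref{dlemma}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{brieskorncor}]
The $d$-invariant of a Brieskorn sphere is even and nonnegative. If it is zero, then every strongly fillable contact structure has $c_{red}\neq0$ (\cite{MTctype}; see \cite[Corollary 2.6]{MT}). So $d(Y)\geq2$ by Theorem \ref{obstrthm}, and Lemma \ref{dlemma} gives
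\[
8\leq4d(Y)\leq b_2(W)\leq b^-(X).
\]
In case (a) the result now follows from Theorem \ref{E8thm}. In case (b), $X$ is either a sphere bundle over the torus, which has $b^-=1$, or a rational surface with $b^-\leq9$. Only the latter is possible, and $d(Y)=2$.
\end{proof}

\section{Applications and examples}\label{appsec}

\subsection{Surgeries on torus knots}

Theorem 1.8 of \cite{MT} excludes Weinstein domains bounded by the spheres $\Sigma(p,q,jpq\pm1)$, apart from the family $\Sigma(p,q,pq-1)$. Infinitely many members of that family carry fillable structures with $c_{red}=0$. We can now treat them as well.

\begin{proposition}\label{torusprop}
Let $Y=\Sigma(p,q,jpq\pm1)$, with $p,q\geq2$ coprime and $j\geq1$. Then $Y$ has an embedding as in Theorem \ref{obstrthm} if and only if $Y=\Sigma(2,3,5)$.
\end{proposition}

\begin{proof}
An embedding of $\Sigma(2,3,5)$ was recalled in the introduction. Conversely, an embedding gives a strongly fillable $\xi$ with $c_{red}(\xi)=0$. By \cite[Corollary 2.6, and Proposition 3.1 with its proof]{MT}, this forces $Y=\Sigma(p,q,pq-1)$, and $\xi$ is filled by a Stein structure with $c_1=0$ on the negative definite plumbing $P$ bounded by $Y$.

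Lemma \ref{dlemma} and Corollary \ref{brieskorncor} give $b_2(P)=4d(Y)=8$. The graph of $P$ has a central vertex, a leg of length $pq-2$, and two other nonempty legs. Hence $pq+1\leq8$, and $\{p,q\}=\{2,3\}$.
\end{proof}

\subsection{ECH capacities}

\begin{proof}[Proof of Corollary \ref{ECHcor}]
By the disjoint union formula \cite{Hutchings} we may assume that the domain $W$ is connected. Each component of $\partial W$ separates $X$ and cuts off a cap. By \eqref{wpositive} these caps carry mutually orthogonal classes of positive square. As $b^+(X)=1$, the boundary $(Y,\xi)$ is connected.

The capacities of $W$ are all finite exactly when the ECH contact class of $(Y,\xi)$ is in the image of every power of $U$ \cite{Hutchings}. By Theorem \ref{obstrthm}, the hypothesis of Theorem \ref{MTa} holds. The proof of that theorem in \cite{MT} shows that the monopole contact class lies in the image of $\overline{HM}(-Y)$, and hence in the image of every power of $U$. Taubes' isomorphism with ECH respects both $U$ and the contact class \cite{TaubesV}.
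\end{proof}

\subsection{Uniruled caps}

Li, Mak and Yasui \cite{LMY} call a 4-dimensional cap {\it uniruled} if $c_1\cdot[\omega,\lambda]>0$ for some choice of $\lambda$. They also define {\it adjunction caps}, which include all caps containing a closed, connected surface of genus $g$ and self-intersection greater than $\max\{0,2g-2\}$. They suggest that the two notions may coincide. Theorem \ref{capthm}(b) and the adjunction formula give one implication, exactly as in the proof of Theorem \ref{obstrthm}.

\begin{proposition}
Every connected uniruled cap is an adjunction cap, and the surface can be taken to be symplectic.\hfill$\Box$
\end{proposition}

\subsection{A convex side that is not Liouville}

Even in $\C P^2$, case (b) of Theorem \ref{obstrthm} is not contained in case (a). The example below uses the classical action obstruction to restricted contact type.

On $T^2\times\R^2$ let $\lambda=p_1\,dq_1+p_2\,dq_2$ and $\omega=d\lambda$, and let $\vartheta=\arg p$. On $\{p\neq0\}$ the Liouville field $V'$ of $\lambda+d\vartheta$ is the radial field plus a field tangent to the tori. So it is transverse to $Y_0=\{|p|=1\}$, where it induces a contact form $\alpha'$. The loop $\Gamma\subset Y_0$ given by $q=\frac12(-\sin\vartheta,\cos\vartheta)$ has $\lambda(\dot\Gamma)=-\frac12$ and $\alpha'(\dot\Gamma)=\frac12$.

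Choose $h:Y_0\to\R$ with $h=0$ and $dh=2\iota_{\dot\Gamma}d\alpha'$ along $\Gamma$. Then $\iota_{\dot\Gamma}d(e^h\alpha')=0$. Flowing $Y_0$ along $V'$ for time $h$ therefore gives a contact type hypersurface on which $\Gamma$ is a positively oriented closed characteristic.

The loop $\Gamma$ is contractible in the convex side $W\cong T^2\times D^2$, so every primitive of $\omega|_W$ has integral $-\pi$ over $\Gamma$. A primitive with outward Liouville field would have positive integral. Hence $W$ is not a Liouville domain. After rescaling, $W$ embeds in a neighborhood of any Lagrangian torus in $\C P^2$.

Question 1.9 of \cite{MT} asks whether the convex side of a contact type hypersurface in $\C P^2$ must be Weinstein. For the induced symplectic form, the answer is therefore no. The example says nothing about the question up to deformation.

\section{Proof of Theorems \ref{mainthm} and \ref{capthm}}\label{proofsec}

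\subsection{Setup and main argument}

Let $(Z,\omega,\lambda)$ be a cap. The Liouville flow gives a collar
\[
N=[-\delta,\delta]\times Y,\qquad \partial Z=\{-\delta\}\times Y,\qquad \lambda=(1+r)\alpha,
\]
where $0<\delta\leq\frac14$, $r$ is the first coordinate, and $\alpha$ is a contact form on $Y$ with kernel $\xi$ and Reeb field $R$. We take $N$ small enough that $\lambda$ is defined on a neighborhood of it. Put $Y_0=\{r=0\}$ and $Z_0=Z-\{r<0\}$.

Fix an $\omega$-compatible almost complex structure $J$ that is {\it adapted} to $N$. This means that on $N$ we have $J\partial_r=R$, and $J$ preserves $\xi$ and is independent of $r$. The metric $g=\omega(\cdot,J\cdot)$ then has the form $dr^2+\alpha^2+(1+r)g_\xi$ on $N$. Unless stated otherwise, norms are operator norms for the metric $kg$, and $C$ denotes a constant independent of $k$ that may change from line to line.

Both theorems follow from the next statement.

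\begin{proposition}\label{keyprop}
Let $L\to Z$ be a hermitian line bundle with a unitary connection of curvature $-i\omega$. Suppose that for each $k$ in an infinite set of positive integers, $\Lk|_N$ has a unit section $\tau_k$ with
\[
\nabla\tau_k=-i(k\lambda+a_k)\tau_k,
\]
where the 1-forms $a_k$ are uniformly $C^1$-bounded with respect to $g$. Then for all large $k$ in this set there is a section $F$ of $\Lk$ such that:
\begin{enumerate}
\item $F$ is a positive multiple of $\tau_k$ near $\partial Z$.
\item $F$ vanishes transversely along a symplectic hypersurface $\Sigma$, and on $\Sigma$ we have $|\dbar F|\leq Ck^{-1/2}|\nabla F|$.
\item $\omega$ has a Weinstein primitive on $Z-\Sigma$ equal to $\lambda+a_k/k$ near $\partial Z$.
\end{enumerate}
\end{proposition}

The section $F$ is the sum of a Donaldson section $s$ and an explicit, nearly holomorphic section that is exponentially large for $r<0$ and exponentially small for $r>0$. The geometric picture is that the zero set of $s$ meets $Y_0$ in the binding of a Giroux--Mohsen open book \cite{GirouxICM}, and the second term closes off this zero set with a page. The proof does not use open books.

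\begin{proof}[Proof of Theorem \ref{capthm}(a)]
Let $L$ be a hermitian line bundle with a unit section $\tau$ near $N$ and relative Chern class $c$. Choose the cutoff $\rho$ equal to 1 near $N$. Since $\omega-d(\rho\lambda)$ represents $2\pi c$ relative to $N$, there is a unitary connection $\nabla_0$ of curvature $-i(\omega-d(\rho\lambda))$ for which $\tau$ is parallel on $N$. Apply Proposition \ref{keyprop} with $\nabla=\nabla_0-i\rho\lambda$, $\tau_k=\tau^{\otimes k}$ and $a_k=0$. By (1), the hypersurface $\Sigma$ is Lefschetz dual to $kc$.

The critical points of a Weinstein structure have index at most $n$ \cite[Lemma 11.13]{CE}. Turning the Morse function upside down, we see that $Z$ is obtained from a disk bundle over $\Sigma$ by attaching handles of index at least $n$. So $(Z,\Sigma)$ is $(n-1)$-connected. In particular, each component of $Z$ contains exactly one component of $\Sigma$. A Hamiltonian diffeomorphism supported in $\Int Z$ then moves $\Sigma$ through any given interior point, and preserves the other properties.
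\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Clearly (2) implies (1). For the converse let $Z=X-\Int W$, extend $\lambda$ slightly into $Z$, and choose the collar $N$ as above. Let $L\to X$ have Chern class $c$ and a unitary connection of curvature $-i\omega$. By (1), $\Lk$ has a unit section $\tau_k$ over $W'=W\cup N$, and $\nabla\tau_k=-i(k\lambda+a_k)\tau_k$ for a closed real 1-form $a_k$.

We bound $a_k$ by a gauge transformation, as in \cite{AGM,MT}. Fix closed 1-forms $b_1,\ldots,b_\ell$ on $W'$ representing a basis of $H^1(W';2\pi\Z)$. Multiplying $\tau_k$ by a map $W'\to S^1$ changes $a_k$ by an arbitrary closed form with periods in $2\pi\Z$. So we may assume $a_k=\sum t_jb_j$ with $0\leq t_j<1$.

Proposition \ref{keyprop} now applies. The section $F$ extends over $W$ as a positive multiple of $\tau_k$, so $\Sigma$ is Poincar\'e dual to $kc$. The Weinstein primitive extends over $W$ as $\lambda+a_k/k$. As in the previous proof, $\Sigma$ can be moved through any point of $X-W$.

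If $(W,\lambda)$ is Weinstein, choose the $b_j$ to vanish near the critical points of its Morse function. For large $k$ the Liouville field of $\lambda+a_k/k$ is still gradient-like for that function. The Morse functions on $W$ and on $Z-\Sigma$ are both constant on $\partial W$, and both increase along the Liouville field there. After adding a constant, they can therefore be joined smoothly near $\partial W$.
\end{proof}

\subsection{Construction of the section}

Call a section $s$ of $\Lk$ {\it $K$-bounded} if
\[
|s|,\ |\nabla s|,\ |\nabla\nabla s|\leq K\qquad\text{and}\qquad|\dbar s|,\ |\nabla\dbar s|\leq Kk^{-1/2}.
\]
Call it {\it $\eta$-transverse along} a submanifold $S$ if, at each point of $S$ where $|s|<\eta$, we have $|\ell\circ(\nabla s|_{TS})|\geq\eta$ for every real linear functional $\ell$ of norm one on the fiber. Our analytic input is Mohsen's relative form of the transversality theorem of Donaldson and Auroux \cite{Don,Auroux}; see also \cite{IMP} for the contact case.

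\begin{theorem}[{\cite[Section 1]{Mohsen}}]\label{mohsenthm}
Let $M$ be an almost K\"ahler manifold, not necessarily compact, with a hermitian line bundle $L$ of curvature $-i\omega$. Let $S\subset M$ be a compact submanifold without boundary, and let $K,\epsilon>0$. Then there is $\eta>0$ such that, for all large $k$ and every $K$-bounded section $s$ of $\Lk$, there is an $\epsilon$-bounded section $t$ for which $s+t$ is $\eta$-transverse along $S$.
\end{theorem}

We take $M=\Int Z$. The conclusion also holds for $S=Z_0$. To see this, choose a closed submanifold of $M\times\C$ that contains a neighborhood of $Z_0\times\{0\}$ in $M\times\{0\}$ as an open subset. The rounded boundary of $Z_1\times[0,1]$ will do, for a slightly larger domain $Z_1$. Apply the theorem to the product of $s$ with the holomorphic Gaussian $e^{-k|z|^2/4}$, and restrict the perturbation to $M\times\{0\}$.

\begin{lemma}\label{slemma}
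There is $\eta>0$ such that for all large $k$ there is a $C$-bounded section $s$ of $\Lk$ over $\Int Z$ with the following properties:
\begin{enumerate}
\item[(i)] At each point of $Z_0$ where $|s|<\eta$, we have $|\nabla s|\geq\eta$.
\item[(ii)] At each point of $Y_0$ where $|s|<\eta$, we have $|(\nabla s)|_\xi|\geq\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
First perturb the zero section to be $\eta_1$-transverse along $Y_0$. Then add an $\frac12\eta_1$-bounded section to make it $\eta_2$-transverse along $Z_0$. The result is $\eta$-transverse along both, with $\eta=\min\{\frac12\eta_1,\eta_2\}$. This gives (i). For (ii), choose $\ell$ with $\ell(\nabla_Rs)=0$ and use the orthogonal splitting $TY_0=\R R\oplus\xi$.
\end{proof}

On $N$ define
\[
u=e^{-k(r+r^2/2)},\qquad v=k^{1/2}u,\qquad\theta=k^{1/2}(dr+i\alpha),
\]
and set $u=v=0$ outside $N$. The form $\theta$ is complex linear, has norm one, and vanishes on $\xi$.

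Fix a function $\beta(r)\in[0,1]$ equal to 1 for $r\leq\delta/2$ and to 0 for $r\geq3\delta/4$, and let $\gamma(r)=\beta(-r)$. Extend $\beta$ by 0 and $\gamma$ by 1 to the rest of $Z$. Our section is
\[
F=\gamma s+\beta u\tau_k.
\]
It equals $u\tau_k$ for $r\leq-3\delta/4$, which proves Proposition \ref{keyprop}(1).

The section $\gamma s$ is $C$-bounded. For the second term, the formulas $du=-k(1+r)u\,dr$ and $\lambda=(1+r)\alpha$ give
\begin{equation}\label{derivative}
\nabla(\beta u\tau_k)=\big(-(1+r)\beta v\,\theta+u\,b\big)\tau_k,\qquad b=d\beta-i\beta a_k.
\end{equation}
In particular $\dbar(\beta u\tau_k)=b^{0,1}u\tau_k$. The forms $b$ and $b^{0,1}$ are uniformly $C^1$-bounded for $g$, so they and their covariant derivatives are $O(k^{-1/2})$ for $kg$. Hence, everywhere on $Z$,
\begin{equation}\label{bounds}
|\nabla F|\leq C(1+v),\qquad|\dbar F|\leq Ck^{-1/2}(1+u),\qquad|\nabla\dbar F|\leq Ck^{-1/2}(1+v).
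\end{equation}

Consider the compact set
\[
B=\{\,|F|\geq\eta/2\ \text{ and }\ v\leq k^{1/8}\,\}\subset\Int Z.
\]

\begin{lemma}\label{keylemma}
For large $k$, at every point of $Z-B$ we have $\nabla F\neq0$ and $|\dbar F|\leq Ck^{-1/2}|\nabla F|$.
\end{lemma}

\begin{proof}
By \eqref{bounds} it suffices to bound $|\nabla F|$ below by a fixed positive multiple of $1+u$. Note that
\begin{equation}\label{tail}
v\leq k^{1/2}\exp(-k^{1/4})\qquad\text{outside }\{r\leq k^{-3/4}\}.
\end{equation}

Suppose first that $v>k^{1/8}$. Then $\beta=1$ by \eqref{tail}, and \eqref{derivative} gives, for large $k$,
\[
|\nabla F|\geq\tfrac34v-Ck^{-1/2}u-C\geq\tfrac12v\geq1+u.
\]

At any other point of $Z-B$ we have $u\leq k^{-3/8}$ and $|F|<\eta/2$. Such a point lies in $Z_0$, so $\gamma=1$ near it, and $|s|<3\eta/4$ there for large $k$. We show that $|\nabla F|\geq\eta/2$.

If the point is $(r,y)$ with $0\leq r\leq k^{-3/4}$, then the segment joining it to $(0,y)$ has length at most $k^{-1/4}$ for $kg$. Thus $|s(0,y)|<\eta$, and Lemma \ref{slemma}(ii) applies at $(0,y)$. The derivative $\nabla\nabla s$ is bounded, and the form of $g$ shows that $\xi$ is parallel along the segment. Hence $|(\nabla s)|_\xi|\geq\eta-Ck^{-1/4}$ at $(r,y)$. Since $\theta$ vanishes on $\xi$, formula \eqref{derivative} gives
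\[
|\nabla F|\geq|(\nabla F)|_\xi|\geq\eta-Ck^{-1/4}-Ck^{-1/2}u\geq\eta/2.
\]

At the remaining points $|\nabla s|\geq\eta$ by Lemma \ref{slemma}(i), while $\nabla(\beta u\tau_k)$ tends uniformly to zero by \eqref{derivative} and \eqref{tail}.
\end{proof}

The set $\Sigma=F^{-1}(0)$ is disjoint from $B$. So for large $k$ we have $|\dbar F|<|\partial F|$ along $\Sigma$. This implies that $\nabla F$ is surjective there, and that its kernel is symplectic with the correct orientation \cite[Section 1]{Don}. This proves Proposition \ref{keyprop}(2).

\subsection{The Weinstein structure}

On $Z-\Sigma$ write
\[
\nabla F=-(d\varphi+i\mu)F,\qquad\varphi=-\log|F|,
\]
with $\mu$ a real 1-form. Then $d\mu=k\omega$, and $\mu=k\lambda+a_k$ near $\partial Z$. Define
\[
e=\mu+d\varphi\circ J=-2\operatorname{Im}(\dbar F/F).
\]

As Giroux observed in the closed case \cite{Giroux}, the Liouville field of $\mu$ is gradient-like for $\varphi$ wherever $\dbar F$ is small compared with $\nabla F$. He handles the remaining points by a further transversality argument. We instead subtract the error $e$ near $B$, and restore the symplectic form by Moser's method.

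\begin{proof}[Proof of Proposition \ref{keyprop}(3)]
Outside $B\cup\Sigma$, Lemma \ref{keylemma} gives $d\varphi+i\mu\neq0$ and
\[
|e|\leq Ck^{-1/2}|d\varphi+i\mu|\leq Ck^{-1/2}(2|d\varphi|+|e|).
\]
So for large $k$,
\begin{equation}\label{offB}
|e|\leq Ck^{-1/2}|d\varphi|\quad\text{and}\quad d\varphi\neq0\qquad\text{outside }B\cup\Sigma.
\end{equation}

Fix smooth functions $\chi_1,\chi_2$ with values in $[0,1]$. Let $\chi_1$ equal 0 on $[0,\eta/4]$ and 1 on $[\eta/3,\infty)$, and let $\chi_2$ equal 1 on $(-\infty,\frac16]$ and 0 on $[\frac14,\infty)$. Put
\[
\chi=\chi_1(|F|)\,\chi_2\Big(\frac{\log v}{\log k}\Big),
\]
where the second factor is taken to be 1 outside $N$. Then $\chi$ is smooth, with compact support in $\Int Z-\Sigma$. It equals 1 on the open set $\mathcal U=\{|F|>\eta/3,\ v<k^{1/6}\}$, which contains $B$.

On the support of $\chi$ we have $|F|\geq\eta/4$, $v\leq k^{1/4}$ and $u\leq1$. There \eqref{bounds} gives
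\[
|e|\leq Ck^{-1/2},\qquad|de|\leq C\big(|\nabla\dbar F|+|\dbar F||\nabla F|\big)\leq Ck^{-1/4}.
\]
Since $|d\log v|=(1+r)k^{1/2}$ on $N$, we also have
\[
|d\chi|\leq C\big(k^{1/4}+k^{1/2}/\log k\big).
\]
Together these estimates give
\begin{equation}\label{smallerror}
|d(\chi e)|\leq C/\log k.
\end{equation}

By \eqref{offB}, all critical points of $\varphi$ lie in $B$. So there is a function $h$ with compact support in $\mathcal U$, as $C^2$-small as we like, such that $\psi=\varphi+h$ is Morse. Set
\[
\mu'=\mu-\chi e-dh\circ J.
\]
By \eqref{smallerror} we can choose $h$ so that $|d\mu'-k\omega|\leq C/\log k$.

Now $\mu'+d\psi\circ J=(1-\chi)e$. This form vanishes on $\mathcal U$, and outside $\mathcal U$ we have $d\psi=d\varphi$. Hence \eqref{offB} gives
\[
|\mu'+d\psi\circ J|\leq Ck^{-1/2}|d\psi|\qquad\text{on all of }Z-\Sigma.
\]
The gradient of $\psi$ for $kg$ satisfies $\iota_{\grad\psi}(k\omega)=-d\psi\circ J$. For large $k$ the form $d\mu'$ is symplectic, and the last two estimates show that the field $V'$ defined by $\iota_{V'}d\mu'=\mu'$ satisfies
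\[
|V'-\grad\psi|\leq\frac{C}{\log k}\,|d\psi|.
\]
Therefore $d\psi(V')\geq\frac14(|V'|^2+|d\psi|^2)$ for large $k$. That is, $V'$ is gradient-like for $\psi$.

The forms $d\mu+t\,d(\mu'-\mu)$ are symplectic for $0\leq t\leq1$, and $\mu'-\mu$ has compact support in $\Int Z-\Sigma$. Moser's method gives a diffeomorphism $\Psi$ with compact support in $\Int Z-\Sigma$ and $\Psi^*d\mu'=k\omega$. Then $\frac1k\Psi^*\mu'$ is a primitive of $\omega$ that equals $\lambda+a_k/k$ near $\partial Z$. Its Liouville field is gradient-like for the Morse function $\psi\circ\Psi$, which equals $-\log|F|$ near $\Sigma$ and near $\partial Z$.

Finally, for $r\leq-3\delta/4$ the function $|F|=u$ depends only on $r$ and has negative derivative. Elsewhere $|F|\leq u(-3\delta/4)+C<\frac12u(-\delta)$ for large $k$. So for small $h$ the minimum of $\psi\circ\Psi$ is attained exactly on $\partial Z$, which is a regular level set.
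\end{proof}

\subsection{Non-integral classes}

The perturbation used here is the one in \cite[Section 3.2]{AGM} and \cite[Section 4.3]{MT}.

\begin{proof}[Proof of Theorem \ref{capthm}(b)]
Classes in $H^2(Z,\partial Z;\R)$ are represented by closed forms vanishing near $N$. So there are an arbitrarily small such form $\zeta$ and an integer $m>0$ for which $\frac m{2\pi}[\omega+\zeta,\lambda]$ is integral. Let $\omega'=m(\omega+\zeta)$, so that $(Z,\omega',m\lambda)$ is a cap as in part (a).

For small $\zeta$ there is an $\omega'$-compatible $J$ that is tamed by $\omega$. Near $N$ the two forms are proportional, so we can modify $J$ there to be adapted to the collar of the new cap, keeping both properties.

Carry out the proof of part (a) with this $J$. By Proposition \ref{keyprop}(2), the tangent spaces of $\Sigma$ lie within $O(k^{-1/2})$ of the compact set of $J$-complex hyperplanes in $TZ$. The form $\omega$ is nondegenerate on these hyperplanes and induces their complex orientation. Hence $\Sigma$ is $\omega$-symplectic for large $k$. It is dual to a positive multiple of $[\omega+\zeta,\lambda]$, and $(Z,\Sigma)$ is $(n-1)$-connected. A Hamiltonian diffeomorphism of $(Z,\omega)$ supported in the interior moves it through any given interior point.
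\end{proof}

\end{document}
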